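\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\st}{\mathsf{t}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Convex integration through singularities of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the parametric, relative and $C^{r-1}$-dense $h$-principle for the complement of a fibrewise algebraic singularity in a space of $r$-jets, provided that no piece of the singularity is infinitesimally modelled on the vanishing of a gradient. Ampleness is not required, and the unknown may be a single function. For homogeneous linear operators with constant coefficients the hypothesis is also necessary. We deduce an $h$-principle for directed Lagrangian and Legendrian embeddings of closed manifolds, without wrinkles. We also show that every closed strictly pseudoconvex hypersurface in $\bC^2$, including the sphere, can be approximated by hypersurfaces with no umbilical points.
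\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Classical convex integration}
Let $X\to M$ be a smooth fibre bundle with $n$-dimensional base and $q$-dimensional fibres, and let $r\geq1$. We use the notation of \'Alvarez-Gavela \cite{AG1}. Thus $X^{(r)}$ is the bundle of $r$-jets, $s^{(l)}$ is the $l$-jet component of a section $s:M\to X^{(r)}$, and $s$ is $l$-holonomic if $s^{(l)}$ is the $l$-jet of a section of $X$. An unspecified small neighborhood of a set $A$ is denoted by $Op(A)$.

The fibres of $X^{(r)}\to X^{(r-1)}$ are affine spaces. In coordinates they are modelled on
\[ V=\Sym^r(\bR^n)^*\otimes\bR^q, \]
the space in which the $r$-th derivative $D^ru$ of a map $u:\bR^n\to\bR^q$ takes its values. A vector $\xi^r\otimes v\in V$, where $\xi$ is a covector and $v\in\bR^q$, is called primitive. It is the formal analogue of a pure partial derivative. Primitive vectors span $V$. The translates of $\xi^r\otimes\bR^q$ are the principal subspaces.

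Given a closed set $\Sigma\subset X^{(r)}$, the singularity, one looks for sections of $X$ whose $r$-jets avoid $\Sigma$. On a closed manifold the standard tool is the following consequence of Gromov's theory of ample relations \cite{G73,G86,S98,EM}.

\begin{theorem}[Gromov]\label{gromov}
Suppose that every principal subspace either lies in $\Sigma$ or meets it in a stratified subset of codimension at least two. Then every $(r-1)$-holonomic section which avoids $\Sigma$ is homotopic, in the complement of $\Sigma$, to a holonomic section.
\end{theorem}

When $q=1$ the principal subspaces are lines, and Theorem \ref{gromov} applies only if $\Sigma$ is a union of whole fibres. This is a serious restriction, because Lagrangian submanifolds, Legendrian submanifolds and hypersurfaces are all described locally by one function. Accordingly, the directed Lagrangian embeddings of \cite{AG1} are directed only near a polyhedron of positive codimension, and the global approximation theorem of \cite{AG2} allows the embedding to acquire wrinkles.

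Some hypothesis is certainly needed when $q=1$. The singularity $\{du=0\}$ has codimension $n$, yet no function on a torus avoids it. The goal of this paper is to show that it suffices to exclude singularities of this one kind.

\subsection{Gradient-free singularities}
The symbol of a linear subspace $T\subset V$ is the polynomial map
\[ \sigma(\xi,v)=\xi^r\otimes v \bmod T\ \in V/T. \]

\begin{definition}
The subspace $T$ has gradient type if $\sigma(\xi,v)=Q(\xi,v)\,p(\xi)$, where $Q$ is a real-valued polynomial and $p:(\bR^n)^*\to V/T$ is constant or linear.
\end{definition}

Equivalently, the equation $D^ru\in T$ says that a single scalar expression $Qu$ vanishes, or that some of its first derivatives vanish. Every subspace of codimension at most one has gradient type. No subspace of codimension greater than $n$ does, since the values of $p$ must span $V/T$. A subspace which contains a subspace of gradient type has gradient type itself.

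\begin{definition}
A real algebraic set $\Sigma\subset V$ is gradient-free if it contains no nonempty smooth submanifold all of whose tangent spaces have gradient type. A closed set $\Sigma\subset X^{(r)}$ is gradient-free if its intersection with each fibre of $X^{(r)}\to X^{(r-1)}$ is a gradient-free real algebraic set.
\end{definition}

\begin{remark}\label{test}
Suppose that an algebraic set $\Sigma\subset V$ is covered by finitely many submanifolds, none of whose tangent spaces has gradient type. Then $\Sigma$ is gradient-free. Indeed, by Baire's theorem any submanifold of $\Sigma$ has an open piece inside one of them.
\end{remark}

\begin{theorem}[$h$-principle for gradient-free singularities]\label{main}
Let $M$ be compact, let $\Sigma\subset X^{(r)}$ be gradient-free and let $s$ be an $(r-1)$-holonomic section which avoids $\Sigma$. Then there is a homotopy $s_\tau$, $\tau\in[0,1]$, of $(r-1)$-holonomic sections with $s_0=s$ and with the following properties.
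\begin{itemize}
\item $s_\tau$ avoids $\Sigma$ for all $\tau$.
\item $s_1$ is holonomic.
\item $s_\tau^{(r-1)}$ is arbitrarily $C^0$-close to $s^{(r-1)}$.
\item If $s$ is holonomic on $Op(A)$ for a closed set $A\subset M$, then $s_\tau=s$ on $Op(A)$.
\end{itemize}
\end{theorem}

\begin{remark}\label{comments} $ $
\begin{enumerate}
\item The hypothesis on $\Sigma$ is only used over a neighborhood of the image of $s^{(r-1)}$.
\item Suppose that $X$ is a vector bundle, fix a norm on $X^{(r)}$ and write $s^{(r-1)}=j^{r-1}h$. Then we can arrange that $\|s_\tau-s\|_{C^0}\leq C\,\|s-j^rh\|_{C^0}$, with $C$ independent of $s$ and $\Sigma$. In particular, if $j^rh$ is a $C^0$-limit of such sections $s$, then $h$ is a $C^r$-limit of sections whose $r$-jets avoid $\Sigma$.
\end{enumerate}
\end{remark}

\subsection{Parametric version}
Let $Z$ be a compact manifold, possibly with boundary.

\begin{theorem}[parametric $h$-principle for gradient-free singularities]\label{parametric}
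Let $M$ be compact and let $\Sigma_z\subset X^{(r)}$, $z\in Z$, be gradient-free sets whose union is closed in $Z\times X^{(r)}$. Let $s_z$ be a smooth family of $(r-1)$-holonomic sections such that $s_z$ avoids $\Sigma_z$ and is holonomic for $z\in Op(\partial Z)$. Then there is a smooth family of homotopies $s_{z,\tau}$ with the following properties.
\begin{itemize}
\item For each $z$ the conclusions of Theorem \ref{main} hold for $s_z$ and $\Sigma_z$.
\item $s_{z,\tau}=s_z$ for $z\in Op(\partial Z)$.
\end{itemize}
\end{theorem}

Suppose that $X^{(r)}\setminus\Sigma$ is a fibre bundle over $X^{(r-1)}$. Since $X^{(r-1)}\to X$ has contractible fibres, homotopy lifting deforms any family of sections avoiding $\Sigma$ to an $(r-1)$-holonomic one. Theorem \ref{parametric} then gives the full $h$-principle: the inclusion of the holonomic sections into all sections of $X^{(r)}\setminus\Sigma$ is a weak homotopy equivalence.

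For instance, the theorem applies to any singularity whose fibres are algebraic of codimension at least $n+1$, and the example $\{du=0\}$ shows that this bound is optimal. One may compare Vassiliev's homological $h$-principle \cite{V}, which concerns invariant singularities of codimension at least $n+2$ in the whole jet space. In the linear case we obtain a complete answer. Write $\bT^n=\bR^n/2\pi\bZ^n$.

\begin{corollary}
Let $T\subsetneq V$ be a linear subspace. The relation $D^ru\notin T$ for maps $u:\bT^n\to\bR^q$ satisfies the full $h$-principle if and only if $T$ does not have gradient type.
\end{corollary}

\begin{proof}
If $T$ does not have gradient type, then it is gradient-free. Otherwise $D^ru\bmod T=p(\partial)Qu$. If $p$ is linear, this vanishes at a maximum of $Qu$. If $p$ is constant, then $Qu$ has mean zero and so vanishes somewhere. Thus there are no solutions, although there are formal ones.
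\end{proof}

We do not decide the $h$-principle for general nonlinear singularities of gradient type.

\subsection{Applications to symplectic and contact topology}
Let $\Lambda_n(W)\to W$ be the Lagrangian Grassmannian bundle of a symplectic manifold $W^{2n}$, and let $G(df):L\to\Lambda_n(W)$ be the Gauss map of a Lagrangian embedding $f$. A tangential rotation of $f$ is a homotopy $G_\tau$ of $G(df)$ through maps covering $f$. The embedding is $D$-directed if $G(df)$ takes values in $D\subset\Lambda_n(W)$.

The tangent space to the Lagrangian Grassmannian at a plane $\Pi$ is $\Sym^2\Pi^*$, so the definitions above apply with $r=2$ and $q=1$. A subspace of $\Sym^2\Pi^*$ has gradient type exactly when its annihilator in $\Sym^2\Pi$ has dimension at most one or consists of quadratic polynomials with a common linear factor. We call a closed set $\Sigma\subset\Lambda_n(W)$ gradient-free if its fibres are real algebraic and contain no nonempty submanifold all of whose tangent spaces have gradient type.

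\begin{theorem}[directed Lagrangian embeddings]\label{lagrangian}
Let $D\subset\Lambda_n(W)$ be the complement of a gradient-free set. Let $f^z:L\to W$, $z\in Z$, be Lagrangian embeddings of a closed manifold. Let $G^z_\tau$ be tangential rotations such that $G^z_1(L)\subset D$ for all $z$ and $G^z_\tau=G(df^z)$ for $z\in Op(\partial Z)$. Then there are compactly supported Hamiltonian isotopies $\varphi^z_\tau$ with the following properties.
\begin{itemize}
\item $\varphi^z_1\circ f^z$ is $D$-directed on all of $L$.
\item The Gauss maps of $\varphi_1^z\circ f^z$ are homotopic to $G_1^z$ through maps into $D$, relative to $\partial Z$.
\item $\varphi^z_\tau$ is $C^0$-small, and is the identity for $z\in Op(\partial Z)$.
\end{itemize}
\end{theorem}

\begin{proof}
We omit $z$ from the notation; all choices are made in families. Lift $G_\tau$ to a path of symplectic bundle automorphisms of $TW$ along $f(L)$, and extend using a tubular neighborhood. We obtain automorphisms $A_\tau$ of $TW$, equal to the identity for $\tau=0$, outside a compact set and for $z\in Op(\partial Z)$, such that $A_\tau G(df)=G_\tau$. Fix a compatible almost complex structure $J$. Choose $1=\tau_0>\dots>\tau_m=0$ so that each $B_k=A_{\tau_{k+1}}^{-1}A_{\tau_k}$ satisfies $\|B_k-id\|<1/2$ in the associated metric.

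Put $D_k=A_{\tau_k}^{-1}D$. The embedding $f_0=f$ is $D_0$-directed. Suppose that $f_k$ is $D_k$-directed. Take a Weinstein neighborhood of $f_k(L)$ whose cotangent fibres are tangent to $J\,df_k(TL)$ along the zero section. The planes $B_kG(df_k)$ lie in $D_{k+1}$ and are transverse to these fibres. They therefore define a section $s$ of $J^2(L,\bR)$ with $s^{(1)}=0$.

Near the zero $1$-jet, the $2$-jets whose Lagrangian planes are not in $D_{k+1}$ form a gradient-free set. Theorem \ref{parametric} deforms $s$ in its complement to the $2$-jet of a $C^1$-small function $h$. The graph of $dh$ is a $D_{k+1}$-directed embedding $f_{k+1}$. It is obtained from $f_k$ by the flow of the pullback of $\pm h$, multiplied by a fixed cutoff in the Weinstein neighborhood. This flow is $C^0$-small. Applying $A_{\tau_{k+1}}$ to the deformation of $s$ gives a homotopy in $D$ from $A_{\tau_k}G(df_k)$ to $A_{\tau_{k+1}}G(df_{k+1})$. After $m$ steps we are done, because $D_m=D$.
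\end{proof}

The same proof works for Legendrian embeddings and contact isotopies, with $J^1(L,\bR)$ in place of $T^*L$ and the contact distribution in place of $TW$.

\begin{example}
Let $\eta_1,\dots,\eta_k\subset TW$ be Lagrangian distributions and let $m_1,\dots,m_k\geq1$. Set
\[ D=\{\Pi:\ \dim(\Pi\cap\eta_i)\leq m_i\ \text{ for all } i\}. \]
The locus where $\Pi\cap\eta_i$ has a given dimension is a submanifold with conormal space $\Sym^2(\Pi\cap\eta_i)$. In dimension at least two these quadrics have no common factor, so Theorem \ref{lagrangian} applies by Remark \ref{test}. Thus the coranks of the caustics with respect to any finite collection of Lagrangian fibrations can be lowered simultaneously, in families, whenever a tangential rotation lowers them. For one fibration, the removal of singularities of corank at least two is part of the simplification theory of \cite{AG2}, which goes on to treat corank one singularities using Entov's surgery \cite{En}.
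\end{example}

\subsection{Applications to umbilical points}
Let $M\subset\bC^2$ be a strictly pseudoconvex real hypersurface. By Chern and Moser \cite{CM}, its jet at any point can be put by a holomorphic change of coordinates $(z,u+iv)$ in the form
\begin{equation}\label{CM}
v=|z|^2+c\,z^4\bar z^2+\bar c\,z^2\bar z^4+(\text{terms of weight}\geq7),
\end{equation}
where $z$ has weight one and $u$ has weight two. The point is umbilical if $c=0$. This is a closed condition on the $6$-jet of $M$, independent of the choices.

The question whether closed hypersurfaces must have umbilical points goes back to \cite{CM}. Ebenfelt, Son and Zaitsev \cite{ESZ} found $3$-tori without them, leaving open the case of the $3$-sphere, for which we know of no earlier example.

\begin{theorem}\label{CR}
Every closed strictly pseudoconvex hypersurface $M\subset\bC^2$ is a $C^5$-limit of real analytic hypersurfaces without umbilical points. The round sphere is a $C^6$-limit of such hypersurfaces. In particular, there are strictly convex real analytic $3$-spheres in $\bC^2$ without umbilical points.
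\end{theorem}

\begin{proof}
Describe nearby hypersurfaces as normal graphs of functions $h:M\to\bR$, and let $\Sigma\subset J^6(M,\bR)$ consist of the umbilical jets near the zero $5$-jet. Changing a $6$-jet without changing its $5$-jet adds to \eqref{CM} a real homogeneous polynomial of degree six in $z,\bar z,u$, plus higher order terms. Monomials of degree six which contain $u$ have weight at least seven. The normalization of the weight six terms is linear and commutes with the rotations $z\mapsto e^{i\theta}z$. Hence $c$ changes exactly by the coefficient of $z^4\bar z^2$.

The fibres of $\Sigma$ are therefore affine subspaces of codimension two. Up to a constant, their symbol is $\zeta^4\bar\zeta^2=|\zeta|^4\zeta^2$, where $\zeta=\xi(\partial_z)$. The ratio $\operatorname{Im}\zeta^2/\operatorname{Re}\zeta^2$ is not a ratio of linear forms, so $\Sigma$ is gradient-free.

Over the zero $5$-jet, the normal bundle of $\Sigma$ is isomorphic to $(H^*)^{\otimes4}\otimes(\bar H^*)^{\otimes2}$, where $H$ is the complex tangent line bundle of $M$. Since $T\bC^2|_M\simeq H\oplus\bC$, taking determinants shows that $H$ is trivial. So there is a section $s$ with $s^{(5)}=0$ which avoids $\Sigma$, and Theorem \ref{main} applies. For the round sphere the zero section lies in $\Sigma$. We can then take $s$ arbitrarily small and use Remark \ref{comments}(2). Finally, the absence of umbilical points is $C^6$-open, so we may approximate by real analytic hypersurfaces.
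\end{proof}

There is a Riemannian counterpart.

\begin{theorem}
A closed cooriented hypersurface $M$ of a Riemannian manifold is a $C^1$-limit of hypersurfaces with pairwise distinct principal curvatures at every point if and only if $TM$ is a sum of line bundles. The round spheres $S^3\subset\bR^4$ and $S^7\subset\bR^8$ are $C^2$-limits of such hypersurfaces.
\end{theorem}

\begin{proof}
The principal directions show that the condition is necessary. Conversely, over a fixed $1$-jet the second fundamental form of a normal graph is an affine function of $D^2h$, whose linear part is a nonzero scalar. The forms with a multiple eigenvalue make up an algebraic set, which is partitioned into submanifolds by the multiplicities. The symbol of each of these has components $\xi_1^2-\xi_2^2$ and $\xi_1\xi_2$, in orthonormal coordinates on a multiple eigenspace. The set is thus gradient-free.

A splitting of $TM$ into lines can be made orthogonal, and it then gives a field $E$ of symmetric forms with distinct eigenvalues. This is a formal solution over the zero $1$-jet, and we apply Theorem \ref{main}. For the spheres, which are parallelizable, use instead the round second fundamental form plus $\eps E$, together with Remark \ref{comments}(2).
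\end{proof}

\subsection{Idea of the proof}
As in convex integration and in \cite{AG1}, we correct one pure partial derivative at a time. The $r$-jet must then travel along a line in a primitive direction, and this line may hit $\Sigma$. We therefore ask only that the mean value of the jet travel along the line, while the jet itself is allowed to oscillate periodically in several variables. In Section \ref{localization} we reduce the $h$-principle to the existence of one such path for each line.

We cross $\Sigma$ by opening a corridor. This is a slab on which a small oscillation in the remaining derivatives moves the line off $\Sigma$, so that the pure derivative across the slab is unconstrained. In Section \ref{geometry} we find flat corridors in all but one case. In that case, which occurs in codimension two, the corridor is curved, and we construct it in Section \ref{model}. In Section \ref{conclusion} we finish by induction over the strata of $\Sigma$.

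The patching in Lemma \ref{families} adapts Gromov's concatenation of loops \cite{G86,S98}, and formula \eqref{fast} is the usual corrugation, see for example \cite{T}. That periodic oscillations in several directions can achieve more than iterated one-dimensional ones is the point of \v{S}ver\'ak's example \cite{Sv}. Modifying a jet along a hypersurface while controlling the effect elsewhere is in the spirit of removal of singularities \cite{GE} and of the controlled cutoffs of \cite{AG1}. A different extension of convex integration to non-ample relations, based on avoiding bad principal directions, is due to Mart\'inez-Aguinaga and del Pino \cite{MP}.

\section{Localization of the problem}\label{localization}

\subsection{Corrugations}
Put $\cC=C^\infty(\bT^n,\bR^q)$. We call a primitive vector $e=\xi^r\otimes v$ integral if $\xi\neq0$ has integer coefficients, so that $\xi(x)\in\bT^1$ is defined for $x\in\bT^n$. If $\mu$ is a smooth function on $\bT^1$ with mean $\bar\mu$, then
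\begin{equation}\label{onevariable}
\mu(\xi(x))\,e=\bar\mu\,e+D^r\big(G(\xi(x))\,v\big),
\end{equation}
where $G$ is the periodic function of mean zero with $G^{(r)}=\mu-\bar\mu$.

Suppose that $\phi_x\in\cC$ depends smoothly on a point $x$ in a compact subset of $\bR^n$ or in $\bT^n$. For a positive integer $N$ set $\phi^N(x)=N^{-r}\phi_x(Nx)$. The chain rule gives
\begin{equation}\label{fast}
j^{r-1}\phi^N=O(1/N),\qquad D^r\phi^N(x)=(D^r\phi_x)(Nx)+O(1/N),
\end{equation}
uniformly in any further compact parameters. If $x$ ranges over $\bT^n$, then $\phi^N\in\cC$.

\begin{definition}
Let $\Omega\subset V$ be open, let $a\in\Omega$ and let $\lambda\in\bR$. We say that $a$ can be pushed by $\lambda e$ in $\Omega$ if there is a continuous path $(\mu_\theta,\phi_\theta)\in\bR\times\cC$, $\theta\in[0,1]$, such that the following hold.
\begin{itemize}
\item $(\mu_0,\phi_0)=(0,0)$ and $\mu_1=\lambda$.
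\item $a+\mu_\theta e+D^r\phi_\theta(x)\in\Omega$ for all $\theta$ and $x$.
\end{itemize}
\end{definition}

These values form a compact subset of $\Omega$. Hence the path can be taken smooth, it works for all points near $a$, and it can be prolonged slightly beyond $\lambda$. By stopping early we can also push by any amount between $0$ and $\lambda$. The point $a+\lambda e$ need not belong to $\Omega$.

\subsection{Pushing in families}

\begin{lemma}\label{families}
Let $K$ be a compact manifold, possibly with corners, and let $\Omega\subset K\times V$ be open, with fibres $\Omega_k$. Let $a:K\to V$ and $\lambda:K\to\bR$ be smooth and let $e=\xi^r\otimes v$ be integral. Suppose that for every $k$ the point $a(k)\in\Omega_k$ can be pushed by $\lambda(k)e$ in $\Omega_k$. Then there is a smooth family $\phi_k\in\cC$ with the following properties.
\begin{itemize}
\item $a(k)+\lambda(k)e+D^r\phi_k(x)\in\Omega_k$ for all $k$ and $x$.
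\item $\phi_k=0$ for $k\in Op(\{\lambda=0\})$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $a(k)$ can be pushed slightly beyond $\lambda(k)$, and also slightly in either direction. By compactness there is a partition of unity $\rho_i$ on $K$, and for each $i$ there are two smooth paths $(\mu^{i,\pm}_\theta,\phi^{i,\pm}_\theta)$ which are valid for all $k\in\operatorname{supp}\rho_i$ and satisfy there
\[ \mu_1^{i,-}<\min(0,\lambda),\qquad \mu_1^{i,+}>\max(0,\lambda). \]
Set $w_{i,\pm}=\rho_i\max(0,\lambda/\mu_1^{i,\pm})$ and enumerate the pairs $(i,\pm)$ by one index $j$. The continuous functions $w_j\geq0$ vanish where $\lambda$ does, and
\[ \sum_jw_j<1,\qquad \sum_jw_j\,\mu_1^j=\lambda. \]
All the points $\big(k,\,a(k)+\mu^j_\theta e+D^r\phi^j_\theta(x)\big)$ with $k\in\operatorname{supp}w_j$, together with the graph of $a$, lie in a compact set $C\subset\Omega$.

Lay out consecutive disjoint open intervals $I_j(k)\subset(0,2\pi)$ of lengths $2\pi w_j(k)$. Given $\eps>0$, choose smooth functions $\theta_j:K\times\bT^1\to[0,1]$ as follows. The support of $\theta_j$ is a compact subset of the open set $\{(k,t):t\in I_j(k)\}$, and $\theta_j(k,t)=1$ whenever $t\in I_j(k)$ is at distance at least $\eps$ from both endpoints. The function
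\[ \mu(k,t)=\sum_j\mu^j_{\theta_j(k,t)} \]
has mean $\lambda(k)+O(\eps)$ in $t$. Let $G_k$ be associated to it by \eqref{onevariable}, and put
\[ \phi_k(x)=G_k(\xi(x))\,v+N^{-r}\sum_j\phi^j_{\theta_j(k,\xi(x))}(Nx). \]
At any point at most one $\theta_j$ is nonzero. By \eqref{onevariable} and \eqref{fast}, the value $a(k)+\lambda(k)e+D^r\phi_k(x)$ differs from a point of $C$ over $k$ by $O(\eps)+O_\eps(1/N)$. Since $C$ does not depend on $\eps$ or $N$, it suffices to choose $\eps$ small and then $N$ large. All $\theta_j$ vanish over a neighborhood of $\{\lambda=0\}$, which gives the second property.
\end{proof}

\subsection{The local statement}
The following result contains no parameters and concerns a single fibre.

\begin{theorem}\label{local}
Let $\Sigma\subset V$ be gradient-free, let $a\notin\Sigma$, let $e$ be an integral primitive vector and let $\lambda\in\bR$. If $U$ is an open neighborhood of the segment $[a,a+\lambda e]$, then $a$ can be pushed by $\lambda e$ in $U\setminus\Sigma$.
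\end{theorem}

\begin{proof}[Proof of Theorems \ref{main} and \ref{parametric}, assuming Theorem \ref{local}]
Write $s_z^{(r-1)}=j^{r-1}h_z$. After passing to a fibrewise tubular neighborhood of the family $h_z$, we may assume that $X$ is a vector bundle over $Z\times M$. Dropping $z$ from the notation, we have $s=j^rh+E$, where $E$ is a section of $\Sym^rT^*M\otimes X$.

Fix a finite cover of $Z\times M$ by product charts over which $X$ is trivial, a subordinate partition of unity, and a basis of $V$ made of integral primitive vectors. These give a finite decomposition $E=\sum_i\lambda_ie_i$. Each function $\lambda_i$ is supported in one chart, in which $e_i$ is a constant integral primitive vector. Moreover $\lambda_i$ vanishes wherever $E$ does, and $\sum_i\|\lambda_i\|_{C^0}\leq C\|E\|_{C^0}$.

We remove the terms one at a time. Suppose that $j^rh+E'+\lambda e$ avoids $\Sigma$, where $\lambda e$ is one of the terms and $E'$ is the sum of the others which remain. In the corresponding chart let $a(z,x)\in V$ be the order $r$ component of this section. For $k=(z,x,\tau)$, with $\tau\in[0,1]$, let $\Omega_k$ be the $\eps$-neighborhood of the segment $[a,a-\lambda e]$, minus the fibre of $\Sigma_z$ over $j^{r-1}h_z(x)$. By Theorem \ref{local} we can apply Lemma \ref{families} with the amount $-\tau\lambda$. We obtain a family $\phi_{z,x,\tau}$ which vanishes near $\{\tau\lambda=0\}$. Set
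\[ h_\tau(x)=h(x)+N^{-r}\phi_{z,x,\tau}(Nx),\qquad s_\tau=j^rh_\tau+E'+(1-\tau)\lambda e. \]
The perturbation extends by zero outside the chart. By \eqref{fast} we have $s_\tau^{(r-1)}=j^{r-1}h+O(1/N)$, and the order $r$ component of $s_\tau$ is
\[ a-\tau\lambda e+(D^r\phi_{z,x,\tau})(Nx)+O(1/N). \]
Since the union of the $\Sigma_z$ is closed, $s_\tau$ avoids it for large $N$. The homotopy is constant wherever $\lambda=0$, and it ends at $j^rh_1+E'$. After finitely many steps we reach a holonomic section.

Each step moves the section by at most a fixed multiple of $\|\lambda\|_{C^0}+\eps$. This proves Remark \ref{comments}(2).
\end{proof}

It remains to prove Theorem \ref{local}.

\section{Geometry of gradient-free sets}\label{geometry}

\subsection{Stratification}
We use the basic properties of semialgebraic sets, for which see \cite{BCR}.

\begin{lemma}\label{strata}
A gradient-free set $\Sigma\subset V$ has a finite filtration by closed sets $\Sigma=\Sigma_2\supset\Sigma_3\supset\dots\supset\varnothing$ such that each $S_c=\Sigma_c\setminus\Sigma_{c+1}$ is a possibly empty smooth submanifold of codimension $c$, none of whose tangent spaces has gradient type.
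\end{lemma}

\begin{proof}
The set $\Sigma$ contains no submanifold of codimension at most one, so it has codimension at least two. Suppose that $\Sigma_c\subset\Sigma$ is closed and semialgebraic, of codimension at least $c$. Outside a closed semialgebraic subset of codimension greater than $c$, it is a smooth submanifold of codimension $c$. By the Tarski--Seidenberg theorem, the points of this submanifold whose tangent space has gradient type form a semialgebraic set. That set has empty interior in the submanifold, because $\Sigma$ is gradient-free. Its closure therefore has codimension greater than $c$. Let $\Sigma_{c+1}$ be the union of the two exceptional closed sets.
\end{proof}

By transversality, the complement of $\Sigma$ in an open ball is path connected. Since $\Sigma$ is algebraic, a line which is not contained in $\Sigma$ meets it in finitely many points.

\subsection{Symbols}
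The next lemma says when a flat corridor exists and describes the remaining case.

\begin{lemma}\label{symbols}
Let $T\subset V$ have codimension $c$ and not be of gradient type. Then $V$ has a basis of integral primitive vectors $e=\xi^r\otimes v\notin T$, each of which satisfies one of the following.
\begin{enumerate}
\item[(a)] There is $\psi\in\cC$ such that $D^r\psi(x)\notin T+\bR e$ whenever $\xi(x)=0$ in $\bT^1$.
\item[(b)] We have $c=2$ and $r\geq2$. For some integer covector $\eta$ and some linear coordinates on $V/T$, the forms $(P_1,P_2)(\st,\sy)=\sigma(\st\xi+\sy\eta,v)$ satisfy
\begin{equation}\label{pencil}
P_1=\st^r+O(\sy),\qquad P_2=\st^{r-1}\sy+O(\sy^2),
\end{equation}
and the polynomials $P_1(\st,1)$, $P_2(\st,1)$, $\st P_2(\st,1)$ are linearly independent.
\end{enumerate}
The same alternative then holds for $-e$.
\end{lemma}

\begin{proof}
Below, generic means in a nonempty Zariski open set. Integer points are Zariski dense and primitive vectors span $V$, so it suffices to treat generic $(\xi,v)$. The last assertion follows by changing the sign of $v$ and of the coordinates.

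Suppose first that the linear map $\sigma(\xi,\cdot)$ has rank at least two for some $\xi$. For generic $(\xi,v)$ there is then a $v'$ such that $\sigma(\xi,v)$ and $\sigma(\xi,v')$ are independent. Property (a) holds with $\psi(x)=g(\xi(x))v'$, where $g$ is periodic and $g^{(r)}(0)=1$.

Otherwise all $2\times2$ minors of $\sigma$ vanish. By Gauss's lemma $\sigma(\xi,v)=Q(\xi,v)p(\xi)$, where the components of $p$ are homogeneous of some degree $d$ and have no common factor. The values of $p$ span $V/T$, and $d\geq2$ by hypothesis. In particular $c,n,r\geq2$. The complex zero set of $p$ has codimension at least two. Hence on the projective line spanned by a generic pair $\xi,\eta$, the map $p$ has no base points and has degree $d$.

\emph{The case $c=2$.} The restriction of $p$ to this line is a rational function of degree $d$, which for a generic pair is unramified at $\xi$. This allows the normalization \eqref{pencil}. A linear relation among $P_1(\st,1)$, $P_2(\st,1)$ and $\st P_2(\st,1)$ would force $P_1/P_2$ to have degree at most one. So (b) holds.

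\emph{The case $c\geq3$.} We claim that the values of $p$ on a generic projective line span a space of dimension at least three. If not, the complex rational map $p:\mathbb{P}^{n-1}\dashrightarrow\mathbb{P}^{c-1}$ sends a generic line onto a line with degree $d\geq2$. Then a generic line through a generic point $\xi$ contains a second point of the fibre through $\xi$. This fibre must have codimension at most one, so the closure of the image of $p$ is an irreducible curve. That curve contains a line and hence equals it, contradicting $c\geq3$.

By the claim there are $E_1,E_2\in\Sym^r\langle\xi,\eta\rangle\otimes v$ which are independent modulo $T+\bR e$. Subtracting multiples of $e$, we may assume that they have no $\xi^r$ term. Write $t=\xi(x)$ and $y=\eta(x)$. Near $t=0$ set
\[ \psi=v\sum_{j<r}\frac{t^j}{j!}\,g_j(y), \]
and cut off in $t$ to get an element of $\cC$. Along $t=0$ we have $\partial_t^r\psi=0$ and $\partial_t^j\partial_y^{r-j}\psi=g_j^{(r-j)}(y)\,v$ for $j<r$. We can therefore choose the $g_j$ as combinations of $\cos y$ and $\sin y$ so that $D^r\psi=\cos y\,E_1+\sin y\,E_2$ along $t=0$. This proves (a).
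\end{proof}

\section{The curved corridor}\label{model}

\subsection{The linear model}
In this section $P_1$ and $P_2$ are as in Lemma \ref{symbols}(b). We let them act on functions of $(t,y)$ by substituting $\partial_t,\partial_y$ for $\st,\sy$.

\begin{proposition}\label{curved}
There is a continuous path $(\mu_\theta,\phi_\theta)\in\bR\times C^\infty(\bT^2)$ with the following properties.
\begin{itemize}
\item $(\mu_0,\phi_0)=(-1,0)$ and $\mu_1>0$.
\item $(\mu_\theta+P_1\phi_\theta,\ P_2\phi_\theta)$ vanishes nowhere, for every $\theta$.
\end{itemize}
\end{proposition}

Call a smooth function $u(t,y)$ on $\bR\times\bT^1$ admissible if on each of $\{t\leq-1\}$ and $\{t\geq1\}$ it is a polynomial in $t$ alone, of degree less than $r$. Let $\mu(u)$ be the mean of $\partial_t^ru$ over $[-\pi,\pi]\times\bT^1$. The difference between $u$ and its average in $y$ is supported in $|t|\leq1$. Applying \eqref{onevariable} to that average, we obtain for $|t|\leq\pi$
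\[ D^ru=\mu(u)\,dt^r+D^r\phi, \]
where $\phi\in C^\infty(\bT^2)$ depends linearly and continuously on $u$. It therefore suffices to find a path of admissible functions $u$, starting at zero and ending with $\mu(u)>1$, along which the pair
\[ A_1=P_1u-1,\qquad A_2=P_2u \]
never vanishes.

\subsection{The building blocks}
The three polynomials in Lemma \ref{symbols}(b) are independent over $\bC$ as well. By homogeneity, so are the differential operators $P_1(\partial_t,i)$, $P_2(\partial_t,i)$ and $\partial_tP_2(\partial_t,i)$. Choose a smooth complex-valued function $g(t)$, supported in $(-1,1)$, on which they take the values $1$, $0$ and $0$ at $t=0$. Put
\[ \psi_1=\kappa\operatorname{Re}\big(e^{iy}g(t)\big),\qquad m(y)=\kappa\cos y, \]
where $\kappa>0$ is so small that $|P_1\psi_1|\leq1/2$ everywhere. Then $\kappa\leq1/2$, and
\begin{equation}\label{psi1}
P_1\psi_1=m+O(t),\qquad P_2\psi_1=O(t^2).
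\end{equation}

The function $\ell=m-m^2+\kappa^2/2$ has mean zero, so it has a periodic primitive $L(y)$. Let $\chi(t)$ be a cutoff supported in $(-1,1)$ and equal to one on $[-1/2,1/2]$. By \eqref{pencil}, the function $\psi_2=\chi(t)\,t^{r-1}L(y)/(r-1)!$ satisfies
\begin{equation}\label{psi2}
P_2\psi_2=\ell+O(t).
\end{equation}

The corridor will follow the curve $t=\eps\gamma(y)$, where $\gamma=\kappa\sin y$, so that $\gamma'=m$. Let $\beta:\bR\to[0,1]$ be a smooth function supported in $[-2,2]$ and equal to one on $[-1,1]$. Define $H$ by $H^{(r)}=2\beta$ and $H=0$ on $(-\infty,-2]$. For small $\eps>0$ consider the admissible function
\[ w=\eps^r\Big[\chi(t)\,H\big(t/\eps-\gamma(y)\big)+\big(1-\chi(t)\big)H(t/\eps)\Big], \]
and set $B=2\beta(t/\eps-\gamma(y))$. We claim that, uniformly on $\bR\times\bT^1$,
\begin{equation}\label{w}
P_1w=B+O(\eps),\qquad P_2w=-\eps mB+O(\eps^2).
\end{equation}

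For $|t|\leq1/2$ we have $\partial_t^rw=B$ and $\partial_t^{r-1}\partial_yw=-\eps mB$. For $i\leq r-2$, the derivative $\partial_t^i\partial_y^{r-i}w$ is a sum of terms $\eps^{r-i}H^{(i+j)}(t/\eps-\gamma)$ with $1\leq j\leq r-i$ and with bounded coefficients. If $i+j=r$, such a term is $O(\eps^{r-i})$. If $i+j<r$, then $H^{(i+j)}$ grows at most like a polynomial of degree $r-1-i-j$, and the term is $O(\eps^{1+j})$. In both cases it is $O(\eps^2)$.

For $t\leq-1/2$ we have $w=0$. For $t\geq1/2$ we may replace $H$ by a polynomial of degree $r-1$. There $w$ is a polynomial in $t$ of degree $r-1$, plus a function which is $O(\eps^2)$ in $C^r$. Together with \eqref{pencil}, these estimates prove \eqref{w}.

\subsection{Proof of Proposition \ref{curved}}
The path has three stages, and $\eps$ is fixed and small throughout.

First move linearly from $0$ to $\psi_1+\eps\psi_2$. During this stage $A_1\leq-1/2+O(\eps)<0$.

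Next follow $u=\psi_1+\eps\psi_2+\theta w$ for $0\leq\theta\leq1$. Where $|t|\geq3\eps$ we have $B=0$, so again $A_1<0$. Where $|t|\leq3\eps$, formulas \eqref{psi1}, \eqref{psi2} and \eqref{w} give
\[ A_1=m-1+\theta B+O(\eps),\qquad A_2=\eps\ell-\eps\theta mB+O(\eps^2). \]
The terms containing $B$ cancel in the combination
\[ A_2+\eps mA_1=\eps(\ell+m^2-m)+O(\eps^2)=\tfrac12\eps\kappa^2+O(\eps^2)>0. \]
Hence $A_1$ and $A_2$ do not vanish simultaneously.

At the end of the second stage we have $B=2$ on the flat strip $|t|\leq\eps/2$. On this strip $A_1=m+1+O(\eps)>0$. In the last stage we add increasing multiples of a function of $t$ alone, whose $r$-th derivative is nonnegative, nonzero and supported in the strip. This leaves $A_2$ unchanged, and it changes $A_1$ only by increasing it where it is already positive. It makes $\mu(u)$ as large as we wish. \qed

\section{Passing through the strata}\label{conclusion}

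\subsection{Passable points}
Fix a gradient-free set $\Sigma\subset V$ and put $\Omega=V\setminus\Sigma$.

\begin{definition}
A point $a_0\in V$ is passable if each neighborhood $U$ of $a_0$ contains a neighborhood $U'$ with the following property. For all $a,b\in U'\cap\Omega$ there is a continuous path $\phi_\theta\in\cC$ with $\phi_0=\phi_1=0$ such that
\[ (1-\theta)a+\theta b+D^r\phi_\theta(x)\in U\cap\Omega\qquad\text{for all }\theta,x. \]
\end{definition}

Every point of $\Omega$ is passable. Note that the path is required to return to $\phi=0$. This allows us to cross several points in succession without accumulating oscillations.

\begin{lemma}\label{segment}
Let $a\in\Omega$ and suppose that all points of the segment $[a,a+\lambda e]$ are passable. Then $a$ can be pushed by $\lambda e$ in $U\cap\Omega$, for any open neighborhood $U$ of the segment.
\end{lemma}

\begin{proof}
The line through $a$ in the direction $e$ meets $\Sigma$ in finitely many points. Move along it with $\phi=0$. Cross each point of $\Sigma$ on the segment by applying the definition to two nearby points of the line, one on either side. If $a+\lambda e\in\Sigma$, stop during the last crossing.
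\end{proof}

Thus Theorem \ref{local} follows once we know that every point is passable. The next lemma allows us to choose convenient directions when we check this.

\begin{lemma}\label{basis}
Let $a_0\in V$ and let $e_1,\dots,e_d$ be a basis of $V$ made of integral primitive vectors. Suppose that the following holds for each $e=\pm e_i$.
\begin{enumerate}
\item[$(*)$] For each neighborhood $U$ of $a_0$ there are a neighborhood $U'$ of $a_0$ and $\lambda>0$ such that every $a\in U'\cap\Omega$ can be pushed by $\lambda e$ in $U\cap\Omega$.
\end{enumerate}
Then $a_0$ is passable.
\end{lemma}

\begin{proof}
Given $U$, use $(*)$ repeatedly to choose open neighborhoods $U\supset U_d\supset\dots\supset U_0$ of $a_0$ and $\delta>0$ such that every point of $U_{i-1}\cap\Omega$ can be pushed by $\lambda e_i$ in $U_i\cap\Omega$ whenever $|\lambda|\leq\delta$. Let $U'\subset U_0$ be a small ball about $a_0$. Given $a,b\in U'\cap\Omega$, join them by a smooth path $a_\theta$ in $U'\cap\Omega$ and write
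\[ (1-\theta)a+\theta b=a_\theta+\sum_i\lambda_i(\theta)e_i. \]
The $\lambda_i$ vanish at $\theta=0,1$, and $|\lambda_i|\leq\delta$ if $U'$ is small enough.

We construct smooth paths $\phi^i_\theta\in\cC$, vanishing at $\theta=0,1$, such that
\[ F^i(\theta,x)=a_\theta+\sum_{j\leq i}\lambda_j(\theta)e_j+D^r\phi^i_\theta(x)\in U_i\cap\Omega. \]
Start with $\phi^0=0$. Given $\phi^{i-1}$, apply Lemma \ref{families} over $K=[0,1]\times\bT^n$ to the points $F^{i-1}(\theta,x)$, the amounts $\lambda_i(\theta)$ and the open set $U_i\cap\Omega$. Call the resulting family $\psi_{\theta,x}$. By \eqref{fast} we can take $\phi^i_\theta(x)=\phi^{i-1}_\theta(x)+N^{-r}\psi_{\theta,x}(Nx)$ for large $N$. The path $\phi^d$ is the one required.
\end{proof}

\subsection{Conclusion of the proof}
We use the filtration of Lemma \ref{strata} and show by induction on $c$ that all points outside $\Sigma_c$ are passable. For $c=2$ these are the points of $\Omega$.

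Assume the statement for some $c$. Let $a_0\in S=S_c$ and $T=T_{a_0}S$. By Lemma \ref{basis} it suffices to prove $(*)$ for a vector $e=\xi^r\otimes v\notin T$ which satisfies one of the two alternatives of Lemma \ref{symbols}. We may take $U$ to be a small open ball about $a_0$ which is disjoint from $\Sigma_{c+1}$. By induction, every point of $U\setminus S$ is passable.

\medskip
\noindent\emph{Case (a).} Since $e\notin T$, projection along $e$ embeds a neighborhood of $a_0$ in $S$. After shrinking $U$ there is therefore a submersion $f:U\to\bR^{c-1}$ which is constant along lines in the direction $e$, vanishes on $S\cap U$, and satisfies $\ker df_{a_0}=T+\bR e$. Let $\psi$ be given by (a). After shrinking $U$ again, we can find a closed interval $I\subset\bT^1$ about $0$, with nonempty interior, such that
\begin{equation}\label{corridor}
df_a\big(D^r\psi(x)\big)\neq0\qquad\text{for all }a\in U\text{ and }\xi(x)\in I.
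\end{equation}
Choose a smaller ball $U'$ about $a_0$ and $\Delta>0$ with $U'+[0,\Delta]e\subset U$. Let $\beta:\bT^1\to[0,1]$ be smooth and supported in $I$, with mean $\bar\beta>0$. We show that every $a\in U'\cap\Omega$ can be pushed by $\Delta\bar\beta\,e$ in $U\cap\Omega$.

For small $\eps>0$, depending on $a$, the points $a+\theta\eps D^r\psi(x)$ with $0\leq\theta\leq1$ lie in $U'\cap\Omega$. This is the first part of the path. Put $a(x)=a+\eps D^r\psi(x)$. If $\eps$ is small enough, then $f(a(x))\neq0$ whenever $\xi(x)\in I$. This is clear if $f(a)\neq0$, and it follows from \eqref{corridor} and Taylor's formula if $f(a)=0$.

Consequently, for $\xi(x)\in I$ the segment $[a(x),a(x)+\Delta e]$ lies in $U\setminus S$. It starts in $\Omega$ and consists of passable points. By Lemma \ref{segment} we may apply Lemma \ref{families} over $K=[0,1]\times\bT^n$ to the points $a(x)$, the amounts $\theta\Delta\beta(\xi(x))$ and the open set $U\cap\Omega$. We obtain a family $\phi_{\theta,x}$ which vanishes for $\theta=0$. By \eqref{fast}, for large $N$ the field
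\[ a+\eps D^r\psi(x)+\theta\Delta\beta(\xi(x))\,e+D^r\big(N^{-r}\phi_{\theta,x}(Nx)\big) \]
takes values in $U\cap\Omega$ for all $\theta$. By \eqref{onevariable} it is the sum of $a+\theta\Delta\bar\beta\,e$ and the $r$-th derivative of a periodic map. This is the second part of the path. Since $U'$ and $\Delta\bar\beta$ do not depend on $a$, we have proved $(*)$.

\medskip
\noindent\emph{Case (b).} Here $c=2$, so $U\cap\Sigma=U\cap S$. Since $e\notin T$, after shrinking $U$ each line in the direction $e$ meets $U\cap\Sigma$ at most once. Take the path of Proposition \ref{curved} and put
\[ F_\theta(x)=\mu_\theta e+D^r\big(\phi_\theta(\xi(x),\eta(x))\,v\big). \]
The image of $F_\theta$ in $V/T$ is $(\mu_\theta+P_1\phi_\theta,\ P_2\phi_\theta)$. The values of $F_\theta$ therefore form a compact subset of $V\setminus T$. Since $S$ is tangent to $T$ at $a_0$, for small $\delta>0$ we have
\[ a_0+\delta F_\theta(x)\in U\cap\Omega\quad\text{for all }\theta,x,\qquad [a_0-\delta e,\ a_0+\delta\mu_1e]\subset U. \]
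Fix such a $\delta$. The same inclusions hold when $a_0$ is replaced by any point $a$ in a small neighborhood $U'$ of $a_0$.

Let $a\in U'\cap\Omega$ and $\lambda=\delta\mu_1$. If the segment $[a,a+\lambda e]$ misses $\Sigma$, we push along it with $\phi=0$. Otherwise the segment $[a-\delta e,a]$ misses $\Sigma$. We then move backwards with $\phi=0$ to $a-\delta e=a+\delta F_0$, and continue with the path $a+\delta F_\theta$. This pushes $a$ by $\lambda e$ in $U\cap\Omega$ and proves $(*)$.

\medskip
The induction is complete, so every point of $V$ is passable. Lemma \ref{segment} now gives Theorem \ref{local}, and with it Theorems \ref{main} and \ref{parametric}. \qed

\begin{thebibliography}{BCR}

\bibitem[AG1]{AG1} D. \'Alvarez-Gavela, \emph{Refinements of the holonomic approximation lemma}, Algebr. Geom. Topol. 18 (2018); arXiv:1605.07258.

\bibitem[AG2]{AG2} D. \'Alvarez-Gavela, \emph{The simplification of singularities of Lagrangian and Legendrian fronts}, Invent. Math. 214 (2018).

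\bibitem[BCR]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[CM]{CM} S. S. Chern and J. K. Moser, \emph{Real hypersurfaces in complex manifolds}, Acta Math. 133 (1974).

\bibitem[ESZ]{ESZ} P. Ebenfelt, D. N. Son and D. Zaitsev, \emph{A family of compact strictly pseudoconvex hypersurfaces in $\bC^2$ without umbilical points}, Math. Res. Lett. 25 (2018).

\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics 48, Amer. Math. Soc., 2002.

\bibitem[En]{En} M. Entov, \emph{Surgery on Lagrangian and Legendrian singularities}, Geom. Funct. Anal. 9 (1999).

\bibitem[G73]{G73} M. Gromov, \emph{Convex integration of differential relations. I}, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

\bibitem[G86]{G86} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[GE]{GE} M. Gromov and Y. Eliashberg, \emph{Removal of singularities of smooth mappings}, Izv. Akad. Nauk SSSR Ser. Mat. 35 (1971).

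\bibitem[MP]{MP} J. Mart\'inez-Aguinaga and \'A. del Pino, \emph{Convex integration with avoidance and hyperbolic $(4,6)$ distributions}, preprint, 2021.

\bibitem[S98]{S98} D. Spring, \emph{Convex integration theory}, Birkh\"auser, 1998.

\bibitem[Sv]{Sv} V. \v{S}ver\'ak, \emph{Rank-one convexity does not imply quasiconvexity}, Proc. Roy. Soc. Edinburgh Sect. A 120 (1992).

\bibitem[T]{T} M. Theilli\`ere, \emph{Convex integration theory without integration}, Math. Z. 300 (2022).

\bibitem[V]{V} V. A. Vassiliev, \emph{Complements of discriminants of smooth maps: topology and applications}, Amer. Math. Soc., 1992.

\end{thebibliography}

\end{document}
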